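\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\K{\mathcal{K}}
\def\W{\mathcal{W}}
\def\Zm{\mathcal{Z}}
\def\m{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\def\rb{\overline{\rho}}
\def\ov{\overline}
\def\wt{\widetilde}
\def\hot{\widehat{\otimes}}
\def\lra{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Integral cohomology of quaternionic Shimura varieties]{On the integral cohomology of quaternionic Shimura varieties with bad reduction}
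\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the integral $\ell$-adic cohomology of compact quaternionic Shimura varieties at every prime $p\neq\ell$ and every level, after localizing at a maximal ideal which satisfies the usual Taylor-Wiles and genericity conditions. It is the tensor product of a multiplicity module with a purely local family of representations of $G(\Q_p)\times W_E$. This turns a virtual identity of Shen into an isomorphism of lattices. It also gives, away from $\ell$, the tensor factorization of mod $\ell$ cohomology predicted by Buzzard, Diamond and Jarvis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper we prove an integral form of the main theorem of Shen \cite{Sh} for quaternionic Shimura varieties. We determine the cohomology lattice itself, with its actions of the full group $G(\Q_p)$ and of the Weil group. The prime $p\neq\ell$ may ramify in the totally real field and in the quaternion algebra.

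Let $F$ be a totally real field, $D$ a quaternion division algebra over $F$ which splits at $d\geq1$ real places, and $G=D^\times$. Let $\wt E$ be the reflex field of the Shimura varieties $Sh_{D,C}$, and $E$ its completion at a place above $p$. The description of the cohomology expected by Langlands and Kottwitz is
\begin{equation}\label{LK}
\sum_i(-1)^i\varinjlim_CH^i(Sh_{D,C}\times\ov\Q_p,\mathcal L_\xi)=\sum_{\pi_f}a(\pi_f)\,\pi_f\otimes(r_\mu\circ\varphi_{\pi_p}|_{W_E})|-|^{-d/2}.
\end{equation}
Extending Reimann's work \cite{Re1,Re2}, Shen proved this as an identity of virtual $\ov\Q_\ell$-representations of $G(\Z_p)\times G(\A_f^p)\times W_E$. He assumed that $p$ is unramified in $F$, and restricted $\mu$ at the places above $p$ where $D$ ramifies. With rational coefficients more is known. Blasius \cite{Bl} determined the monodromy operator at all $p\neq\ell$ for constant coefficients, Nekov\'a\v r \cite{Ne} proved that the global Galois action is semisimple, and Chi and Haines \cite{CH} treated Kottwitz's unitary varieties with non quasi-split local groups in any rank. With torsion coefficients, \cite{DHKZ} gives a compatibility with semisimple $L$-parameters. These results do not describe the integral cohomology, which is not a direct sum over $\pi_f$: different representations $\pi_p$ are glued together by congruences.

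For modular curves, the gluing is described by Emerton's local-global compatibility theorem \cite{Em}. For Shimura curves, Buzzard, Diamond and Jarvis conjectured a tensor factorization of the mod $\ell$ cohomology, cf. \cite{BDJ} section 4. The closest results known to us are Ihara's lemma for Shimura curves, due to Manning and Shotton \cite{MS}, and Manning's multiplicity $2^k$ theorem at minimal level \cite{Ma}, which extends work of Ribet \cite{Ri}. We treat all dimensions, levels and coefficient systems.

Let $k=\ov\F_\ell$, and let $O$ be the ring of integers in a finite extension of $W(k)[1/\ell]$, with uniformizer $\lambda$. Write $\Gamma_L$ for the absolute Galois group of a field $L$. Let $\rb:\Gamma_F\to GL_2(k)$ be modular, and let $\m$ be the corresponding maximal ideal of the Hecke algebra. We assume throughout:
\begin{itemize}
\item[(H1)] $\ell$ is odd and $\rb|_{\Gamma_{F(\zeta_\ell)}}$ is irreducible; if $\ell=5$, its projective image is not $PSL_2(\F_5)$.
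\item[(H2)] Some prime $r\neq\ell$ splits completely in $F$, and at every place above $r$ the representation $\rb$ is unramified, with ratio of Frobenius eigenvalues different from $r^{\pm1}$.
\end{itemize}
Condition (H2) is automatic when the image of $\rb$ is not solvable, cf. \cite{CT} section 7. For a cuspidal $\pi$ without complex multiplication, both conditions hold for almost all $\ell$, cf. \cite{Dim}.

Let $\xi$ be a continuous representation of an open compact subgroup of $G(\Q_\ell)$ on a finitely generated $O$-module, trivial on a finite index subgroup of $O_F^\times$. For example, $\xi$ may be a lattice in an algebraic coefficient system, or a Serre weight. Put
\[H_{\xi,\m}=\varinjlim_CH^d(Sh_{D,C}\times\ov\Q,\mathcal L_\xi)_\m .\]
The other degrees vanish. The completed Hecke algebra $\T$ acts on $H_{\xi,\m}$ and carries a lift $\rho:\Gamma_F\to GL_2(\T)$ of $\rb$, fixed in section 2.

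For $v\nmid\ell$ let $R_v^\square$ be the universal lifting ring of $\rb_v=\rb|_{\Gamma_{F_v}}$. In section 4 we define a smooth $R_v^\square[D_v^\times]$-module $\Pi_v^\square$ which depends only on $D_v$ and $\rb_v$. If $D_v$ is split, it is the family of Emerton and Helm \cite{EH}. If $D_v$ is a division algebra and $\rb_v$ is reducible, we build it from the universal lift itself. Let $R_p^\square$ and $\Pi_p^\square$ be the completed tensor products over $v|p$, and let $\rho_p^\square$ be the collection of universal lifts. Then $\rho$ gives a map $R_p^\square\to\T$.

\begin{theorem}\label{main}
For every prime $p\neq\ell$ and every $\xi$, there are a smooth $\T[G(\A_f^{p\ell})]$-module $M_\xi^p$ and an isomorphism
\[H_{\xi,\m}\simeq M^p_\xi\otimes_{R_p^\square}\Big(\Pi_p^\square\otimes_{R_p^\square}\big(r_\mu\circ\rho_p^\square|_{W_E}\big)\Big)\]
of $\T[G(\A_f^{p\ell})\times G(\Q_p)\times W_E]$-modules.
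\end{theorem}

Theorem \ref{global} treats any finite set of places prime to $\ell$ at once, and includes the action of $\Gamma_{\wt E}$. For algebraic $\xi$, inverting $\ell$ and semisimplifying recovers the $\m$-part of (\ref{LK}). Reducing modulo $\m$ instead gives the following statement.

\begin{corollary}\label{modl}
There is an isomorphism of $G(\A_f)\times\Gamma_{\wt E}$-representations
\[\varinjlim_CH^d(Sh_{D,C}\times\ov\Q,k)[\m]\simeq\ov\pi_\ell\otimes\Big({\bigotimes_{v\nmid\ell}}'\,\ov\pi_v\Big)\otimes r_\mu(\rb),\]
where $\ov\pi_\ell$ is a smooth representation of $G(\Q_\ell)$, and $\ov\pi_v$ is a representation of $D_v^\times$ which depends only on $D_v$ and $\rb_v$.
\end{corollary}

We use Taylor-Wiles-Kisin patching. There are three main points.
\begin{itemize}
\item For a definite algebra, Ihara's lemma forces the patched Whittaker module at a split place to be flat over the local lifting ring. The Hecke operator used here goes back to Wiles \cite{Wi}. For related freeness theorems see \cite{Di,IKM}.
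\item The monodromy operator at an auxiliary prime identifies a hyperplane section of the patched module in dimension $d$ with a hyperplane section of a summand of the one in dimension $d-1$. The local families are rigid, so the factorization passes from $d-1$ to $d$. The idea of combining patching with an auxiliary ramified prime comes from \cite{MS}.
\item At a ramified place of $D$ where $\rb_v$ is scalar, the monodromy operator of a Shimura curve reduces the problem to a split place. The rank one module which appears is the one found by Manning \cite{Ma} at minimal level.
\end{itemize}

One expects theorem \ref{main} for every irreducible $\rb$, and we do not know how to remove (H1) and (H2). We do not treat the unitary varieties of \cite{Sh}. We also make no assertion about $\ov\pi_\ell$, and we do not compare the $\ov\pi_v$ with the case by case recipe of \cite{BDJ}.

Section 2 collects the known facts on the cohomology. Section 3 computes the monodromy at Iwahori level, and section 4 constructs the local families. In section 5 we factor the patched modules. The theorem and its corollaries are deduced in section 6.

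\section{Some quaternionic Shimura varieties}
We will need to vary the quaternion algebra. So let $D\not\simeq M_2(F)$ be arbitrary, let $\Zm$ be its set of split real places, and put $d=\sharp\Zm\geq0$. If $d=0$, then $Sh_{D,C}$ is the finite set $D^\times\backslash G(\A_f)/C$ with trivial Galois action. Let $Z$ be the center of $G$.

All levels will be products $C=\prod C_v$. We call $C$ \emph{small} if, at some place above $\ell$, its image in the adjoint group is torsion free. In this case, for $C'\subset C$ open and normal, the finite group $Z(\A_f)C/F^\times C'$ acts freely on $Sh_{D,C'}$. Put
\[H(D,C)=H^d(Sh_{D,C}\times\ov\Q,O)_\m,\qquad H=\varinjlim_CH(D,C).\]

Let $\K$ be an algebraic closure of $O[1/\ell]$, identified with $\mathbb C$. Let $\epsilon$ be the cyclotomic character. A cuspidal $\pi$ of parallel weight two has a Galois representation $\rho_\pi$, whose Frobenius semisimple Weil-Deligne representation at $v$ is $\varphi_{\pi_v}|-|^{-1/2}$. When $\rho_\pi$ lifts $\rb$ this holds at all finite places, including those above $\ell$, cf. \cite{Ki2}.

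For a representation $V$ of $\Gamma_F$ over any commutative ring, write $\mathrm{Ind}_F^\Q V=\bigoplus_{\tau:F\to\ov\Q}V_\tau$. Then $\Gamma_{\wt E}$ acts on $r_\mu(V)=\bigotimes_{\tau\in\Zm}V_\tau$. The restriction of $r_\mu(V)$ to $W_E$ depends only on the $V|_{\Gamma_{F_v}}$ for $v|p$, and the same recipe defines $r_\mu\circ\rho_p^\square$. Signs are normalized so that (\ref{LK}) holds.

\begin{proposition}\label{known}
Let $C$ be small.
\begin{enumerate}
\item We have $H^i(Sh_{D,C}\times\ov\Q,k)_\m=0$ for $i\neq d$. If $C'\subset C$ is open and normal, then $H(D,C')$ is projective over $O[Z(\A_f)C/F^\times C']$, and its $C$-invariants are $H(D,C)$.
\item We have $H(D,C)\otimes\K=\bigoplus_\pi\pi_f^C\otimes W_\pi$, where $\pi$ runs through the automorphic representations of $G$ of parallel weight two with $\ov\rho_\pi\simeq\rb$. The representations $W_\pi$ and $r_\mu(\rho_\pi)$ have the same semisimplification.
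\end{enumerate}
\end{proposition}
\begin{proof}
By Chebotarev's theorem, the prime in (H2) can be chosen away from $D$ and $C$. The vanishing is then the generic vanishing theorem, cf. \cite{CT} section 7, \cite{HL} and \cite{YZ}. Thus $H(D,C')$ is torsion free, and it is the only cohomology group of a perfect complex over the group ring. A lattice of finite projective dimension over a finite group ring is projective. The Hochschild-Serre spectral sequence gives the invariants. Part (2) follows from Matsushima's formula and from (\ref{LK}) at almost all primes.
\end{proof}

Let $\omega$ be the Teichm\"uller lift of $\ov\epsilon\det\rb$, viewed also as a character of $Z(\A_f)$. A superscript $\omega$ denotes the $\omega$-eigenspace. Let $\T^\omega$ be the inverse limit over $C$ of the spherical Hecke algebras acting on $H^\omega(D,C)$. By \cite{Ca2} there is a lift $\rho^\omega:\Gamma_F\to GL_2(\T^\omega)$ of $\rb$ which interpolates the $\rho_\pi$. We fix one. All these objects come by completed base change from a finite extension $O_0$ of $\Z_\ell$, and we choose $\rho^\omega$ over $O_0$.

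Let $\Xi$ be the maximal pro-$\ell$ quotient of $Z(\A_f)/\ov{F^\times}$, and let $\eta:\Xi\to O[[\Xi]]^\times$ be the tautological character. Through the reduced norm $Nm$, the ring $\mathcal F$ of locally constant functions $\Xi\to O$ embeds in $\varinjlim H^0(Sh_{D,C}\times\ov\Q,O)$. It is an $O[[\Xi]]$-module by translation. The group $G(\A_f)$ acts on it by $\eta\circ Nm$, and $\Gamma_{\wt E}$ acts by $r_\mu(\eta)$.

\begin{lemma}\label{twist}
The cup product $H^\omega\otimes_O\mathcal F\to H$ is an isomorphism.
\end{lemma}
\begin{proof}
After twisting by $\omega^{-1}$, the center acts on $H$ through $\Xi$. This action is smooth and $\mathcal F$-semilinear, where $z$ acts on $\mathcal F$ by translation by $z^2$. Since $\ell$ is odd, squaring is an automorphism of $\Xi$. The claim follows by Galois descent.
\end{proof}

Accordingly $\T=\T^\omega\hot O[[\Xi]]$, and we take $\rho=\rho^\omega\otimes\eta$.

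\section{Integral models and monodromy}
Assume $d\geq1$. Let $\tau\in\Zm$, and let $w\nmid\ell$ be a finite place at which $D$ splits, with residue characteristic $r$. Let $D'$ be obtained from $D$ by changing the invariants at $\tau$ and $w$, so that its Shimura varieties have dimension $d-1$. Let $I\subset GL_2(F_w)$ be the Iwahori subgroup, and let $C^w$ be small. We consider two cases:
\begin{itemize}
\item[(i)] $d=1$;
\item[(ii)] $r$ is odd and splits completely in $F$, the algebra $D$ splits above $r$, and $C^w$ is maximal at the other places above $r$.
\end{itemize}
Choose an embedding $\ov\Q\to\ov\Q_r$ for which $\tau$ induces $w$. In both cases the completion of $\wt E$ is $F_w$. Let $\sigma$ be an element of its inertia group which maps to a generator of $\Z_\ell(1)$.

\begin{proposition}\label{mono}
The operator $\sigma-1$ factors as
\[H^\omega(D,IC^w)\twoheadrightarrow H^\omega(D',O_{D'_w}^\times C^w)\hookrightarrow H^\omega(D,IC^w),\]
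and the second map has torsion free cokernel. Both maps commute with changes of level and Hecke operators away from $w$ in case (i), and away from $r$ in case (ii).
\end{proposition}
\begin{proof}
A surjection between projective lattices over a finite group ring splits, and so does an injection with torsion free cokernel. By proposition \ref{known} we may therefore shrink the level away from $r$ and drop the superscript $\omega$.

The variety $Sh_{D,IC^w}$ has a projective strictly semistable model. Its geometric special fiber is a union $\mathcal S_1\cup\mathcal S_2$ of two smooth varieties. Each $\mathcal S_i$ is universally homeomorphic to the smooth special fiber at level $GL_2(O_{F_w})C^w$. The intersection $\mathcal S_{12}$ is the locus which is supersingular at $w$, and it is the special fiber of a smooth projective model of $Sh_{D',O_{D'_w}^\times C^w}$. These identifications are Hecke equivariant.

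In case (i) this description is in \cite{Ca1,Ja}. In case (ii) the model is that of \cite{Re2}. Indeed, on the associated unitary Shimura variety an Iwahori structure is a subgroup of order $r$ in an $r$-divisible group of height two and dimension one. So the local structure is that of $X_0(r)$ times a smooth factor, and $\mathcal S_1,\mathcal S_2$ are the loci where the subgroup is the kernel of Frobenius, respectively of a Verschiebung. The description of $\mathcal S_{12}$ is the case of one place of degree one in \cite{TX} section 5.

We use the weight spectral sequence with integral coefficients \cite{Sa}. By proposition \ref{known}, after localization at $\m$ its first page lies in total degree $d$. Hence $H(D,IC^w)$ has a filtration with torsion free graded pieces
\[H^{d-1}(\mathcal S_{12})_\m,\qquad H^d(\mathcal S_1)_\m\oplus H^d(\mathcal S_2)_\m,\qquad H^{d-1}(\mathcal S_{12})_\m(-1).\]
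The operator $\sigma-1$ shifts the filtration by two steps, and maps the last piece isomorphically onto the first.
\end{proof}

\section{Local families at $p$}
Fix $v\nmid\ell$, with residue field $\F_q$ and uniformizer $\varpi$. Let $R=R_v$ be the universal ring for lifts of $\rb_v$ with determinant $\omega_v\epsilon^{-1}$. It is a reduced $O$-flat complete intersection of relative dimension three, cf. \cite{Sho}. By a point of $R$ we mean a $\K$-valued point. We call a point $y$ \emph{nondegenerate} if the associated irreducible representation of $GL_2(F_v)$ has a Whittaker model. We then write $\pi_D(y)$ for its transfer to $D_v^\times$, with $\pi_D(y)=0$ if there is none.

We will define a smooth $R[D_v^\times]$-module $\Pi=\Pi_v$. Let $\Xi_v$ be the pro-$\ell$ completion of $F_v^\times$, with tautological character $\eta_v$. Since $\ell$ is odd, twisting identifies $R_v^\square$ with $R\hot O[[\Xi_v]]$. We then put
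\[\Pi_v^\square=(\Pi\otimes_RR_v^\square)\otimes(\eta_v\circ Nm).\]

Call $v$ \emph{critical} if $\rb_v^{ss}$ is a twist of $1\oplus\ov\epsilon^{-1}$. Our constructions are extended to twists in the obvious way. So at a critical place we assume that $\rb_v\otimes\ov\epsilon$ is an extension with subobject $\ov\epsilon$ and quotient $1$. Then $\omega_v=1$. Let $\varrho$ be the universal lift twisted by $\epsilon$. It is determined by its values at an arithmetic Frobenius $\phi$ and a generator $\sigma$ of $\Z_\ell(1)$, with $\phi\sigma\phi^{-1}=\sigma^q$. Put
\[X_1=\varrho(\phi)-1,\quad X_2=\varrho(\sigma)-1,\quad T=\tr\varrho(\phi),\quad P_n=\tfrac12\sum_{i=0}^{n-1}\tr\varrho(\sigma^i).\]
Every point of $R$ is of one of the following kinds.
\begin{itemize}
\item Unramified: $X_2=0$, and $T$ is the eigenvalue of the Hecke operator $T_v$.
\item Steinberg, or its unramified quadratic twist: $X_2\neq0$ is nilpotent, and $T=q+1$, respectively $T=-q-1$. The twist occurs only if $q\equiv-1\bmod\ell$.
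\item Ramified principal series: $\varrho(\sigma)$ has an eigenvalue $\zeta\neq1$ with $\zeta^{q-1}=1$. Then $P_{q-1}=0$.
\item Supercuspidal: $\varrho(\sigma)$ has an eigenvalue $\zeta\neq1$ with $\zeta^{q+1}=1$. Then $P_{q+1}=T=0$.
\end{itemize}

Let $R^{ur}=R/(X_2)$. Let $R^{St}$ be the quotient of $R$ defined by
\begin{equation}\label{St}
\mathrm{rank}(X_1|X_2)\leq1,\qquad\tr X_1=q-1,\qquad\tr X_2=0,
\end{equation}
and let $L_v$ be the cokernel of the $2\times4$ matrix $(X_1|X_2)$ over $R^{St}$. The equations (\ref{St}) imply the defining relations of $R$. Away from $X_1=X_2=0$, the scheme which they define is open in a vector bundle of rank two over $\mathbb P^1$, the base point being the common image of $X_1$ and $X_2$. So if $\rb_v$ is not scalar, then $R^{St}$ is a power series ring over $O$ and $L_v$ is free of rank one.

Suppose $q\equiv-1$. Then $\varrho(\phi)$ has a basis of eigenvectors $f_\pm$ with eigenvalues congruent to $\pm1$. Put $s=\varrho(\sigma)-\varrho(\sigma)^{-1}$. At each point, conjugation by $\varrho(\phi)$ multiplies $s$ by $q$ or by $-1$. Hence
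\[sf_+=bf_-,\qquad sf_-=cf_+\]
with $b,c\in R$. We have $c=0$ at Steinberg points and $b=0$ at twisted Steinberg points. If moreover $\rb_v$ is unramified, put $x=T-q-1$, and let $z_1,z_2$ be coordinates of the two eigenlines. Then
\begin{equation}\label{node}
R^{ur}=O[[x,z_1,z_2]],\qquad R^{St}=O[[b,z_1,z_2]],\qquad R^{ur}/x=R^{St}/b .
\end{equation}

We now define $\Pi$. There are four cases.

(A) \emph{$D_v$ is split.} Write $SL_2$ for $SL_2(F_v)$, and $M^{(2)}$ for the Whittaker coinvariants of a smooth module $M$. This functor is exact, and $SL_2$ acts trivially on $M$ if $M^{(2)}=0$. Let $\mathfrak Z$ be the center of the integral Bernstein block attached to $\rb_v$, and let $\W$ be the component of the Gelfand-Graev representation in this block. By \cite{He}, $\W$ is finitely generated, projective and $\mathfrak Z$-admissible. Moreover $\W^{(2)}\simeq\mathfrak Z$, and $\Hom(\W,M)=M^{(2)}$ for $M$ in the block. By \cite{HM} there is a map $\mathfrak Z\to R$ interpolating the local Langlands correspondence. We put
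\[\Pi=(\W\otimes_{\mathfrak Z}R)/(\W\otimes_{\mathfrak Z}R)^{SL_2}.\]
Then $\Pi^{(2)}=R$, and $\Pi^{SL_2}=0$ because $SL_2$ is perfect. This is the family of \cite{EH}. It embeds in the product of its fibers at the minimal primes of $R$, and these are the irreducible generic representations given by the local Langlands correspondence.

(B) \emph{$D_v$ is a division algebra and $v$ is not critical.} If $\rb_v$ is reducible, no lift corresponds to a discrete series, and we put $\Pi=0$. If $\rb_v$ is irreducible, all the $\pi_D(y)$ have the same irreducible reduction. Let $P$ be its projective envelope among modules with central character $\omega_v$. By \cite{Da}, $\End(P)$ is the fixed determinant deformation ring of $\rb_v$, compatibly with $y\mapsto\pi_D(y)$. We put $\Pi=P\otimes_{\End(P)}R$.

(C) \emph{$D_v$ is a division algebra, $v$ is critical and $q\not\equiv-1$.} We put $\Pi=L_v$, with trivial action of $D_v^\times$. If $\rb_v$ is scalar, we call $v$ a \emph{scalar place} of $D$.

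(D) \emph{$D_v$ is a division algebra, $v$ is critical and $q\equiv-1$.} Let $\Delta$ be the $\ell$-part of $\F_{q^2}^\times$. Let $\delta\in\Delta$ be the image of $\sigma$ under class field theory for the unramified quadratic extension of $F_v$. All the $\pi_D(y)$ factor through the dihedral quotient $\Delta\rtimes\Z/2$ of $D_v^\times$. Let $R^+$ be the reduced quotient of $R$ given by the Steinberg and supercuspidal components. Define $R^-$ in the same way with the twisted Steinberg component. Then
\[\Pi=R^+f_+\oplus R^-f_-\]
is a quotient of $\varrho$. We let $\delta$ act by $\varrho(\sigma)$, and the generator of $\Z/2$ by $f_\pm\mapsto\pm f_\pm$.

For a smooth $R[D_v^\times]$-module $M$ put $\Theta_v(M)=\Hom_{R[D_v^\times]}(\Pi,M)$. We say that $M$ \emph{factors at $v$} if the evaluation map $\Theta_v(M)\otimes_R\Pi\to M$ is bijective.

\begin{proposition}\label{easy}
Let $M$ be a smooth $R[D_v^\times]$-module whose invariants under open subgroups are finite free over $O$. Assume that $M\otimes\K$ is a finite sum of representations $\pi_D(y)$, with $y$ nondegenerate and $R$ acting through $y$.
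\begin{enumerate}
\item In cases (A), (B), and in case (C) with $\rb_v$ not scalar, $\Theta_v(M)$ is functorially a direct summand of a power of $M^U$, for some open subgroup $U$. In these cases $M$ factors at $v$, except possibly when $v$ is split and critical.
\item In case (D), assume that $M$ is projective over $O[\Delta]$. Then $M$ factors at $v$, and there is a functorial exact sequence
\[0\lra(M^\Delta)^-\lra\Theta_v(M)\lra M^+\lra0,\]
where the signs denote the eigenspaces of $\Z/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) In case (A) we have $M^{SL_2}=0$, so $\Theta_v(M)=\Hom(\W,M)$. The kernel and cokernel of the evaluation map have no Whittaker coinvariants. Their simple subquotients are therefore characters, and there is no character with the required supercuspidal support unless $v$ is critical. In case (B), $\Theta_v(M)=\Hom(P,M)$, and $P$ is a projective generator of its block. In case (C), $\Theta_v(M)\simeq M$.

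(2) Write $s$ also for $\delta-\delta^{-1}$, and put $P=P_{q+1}$. Identities on $M$ can be checked on $M\otimes\K$. We find that $M^\pm$ is an $R^\pm$-module, that $s^2=bc$, and that $P$ acts as $\sum_{i=0}^q\delta^i$. Moreover
\[cPM^+=bPM^-=0,\qquad T=\pm P\ \text{ on }M^\pm.\]
Projectivity gives $\ker s=PM$ and $\ker P=sM$. These two kernels intersect trivially. By definition,
\[\Theta_v(M)=\{(m_+,m_-)\in M^+\times M^-\mid sm_+=bm_-,\ sm_-=cm_+\}.\]

Let $m_+\in M^+$. Since $Pcm_+=0$, there is $m_-\in M^-$ with $sm_-=cm_+$. The element $sm_+-bm_-$ is killed by $s$ and by $P$, so it is zero. Thus $\Theta_v(M)$ surjects onto $M^+$, and by symmetry onto $M^-$. The kernel of the first surjection is $(M^\Delta)^-=PM^-$. By the second surjection, this kernel equals $(P-T)\Theta_v(M)$. As $P-T$ vanishes in $R^+$, we get $\Theta_v(M)\otimes_RR^+=M^+$. The same argument applies to $M^-$.
\end{proof}

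It remains to treat the split critical places and the scalar places. This needs a global argument, for which we prepare two lemmas. For a finite set $J$ of scalar places put $\Lambda_J=\widehat\bigotimes_{v\in J}R_v^{St}$ and $L_J=\widehat\bigotimes_{v\in J}L_v$.

\begin{lemma}\label{cone}
The ring $\Lambda_J$ is a normal Cohen-Macaulay domain. The module $L_J$ is maximal Cohen-Macaulay, and $L_J[1/\ell]$ is invertible. We have $\End(L_J)=\Lambda_J$ and $\Ext^1_{\Lambda_J}(L_J,L_J)=0$. The canonical module of $\Lambda_J$ is a quotient of $L_J\otimes L_J$.
\end{lemma}
\begin{proof}
The two trace equations in (\ref{St}) define a regular ring of dimension seven. In it, the minors of $(X_1|X_2)$ generate an ideal of height three, which is the generic height. By \cite{Ei} A2.6, $R_v^{St}$ and $L_v$ are Cohen-Macaulay of dimension four, and the canonical module is $\mathrm{Sym}^2L_v$. These properties pass to the product over $J$.

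Let $U$ be the complement of the loci $X_1=X_2=0$ for $v\in J$. These loci lie in the special fiber and have codimension four. On $U$ the ring is regular and $L_J$ is invertible. This gives normality and $\End(L_J)=\Lambda_J$. Local cohomology gives $H^1(U,\mathcal O)=0$, so a self-extension of $L_J$ splits on $U$. The splitting extends, since the modules have depth at least two along the complement.
\end{proof}

From now on MCM means maximal Cohen-Macaulay or zero.

\begin{lemma}\label{free}
Let $B$ be a reduced Gorenstein local ring, and let $N$ be an MCM module with the same rank $m$ at all minimal primes. Suppose that for some $0\neq j\in B$ the ring $B/\mathrm{Ann}(j)$ is regular and $N/jN$ is MCM. Then $N$ is free.
\end{lemma}
\begin{proof}
We may assume $m>0$. The module $jN$ is MCM, hence free of rank $m$ over $B/\mathrm{Ann}(j)$. Choose $n_1,\dots,n_m\in N$ such that the $jn_i$ form a basis, and let $f:B^m\to N$ be the corresponding map.

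Let a bar denote reduction modulo a system of parameters. Since $N/jN$ is MCM, $\ov{jN}$ injects into $\ov N$. Hence $j\ov B\neq0$, and $\ov f$ is injective on $j\ov B^m$. As $\ov B$ is Gorenstein, $j\ov B^m$ contains the socle of $\ov B^m$, so $\ov f$ is injective. The length of $\ov N$ is the multiplicity of $N$, which is $m$ times the length of $\ov B$. So $\ov f$ is bijective. Then $f$ is surjective, and it is injective by comparing ranks.
\end{proof}

\section{Patched cohomology}
Fix the algebra of the introduction, a finite set $\Sigma$ of places prime to $\ell$, and a small level away from $\Sigma$. We twist $\rb$ by a global character so that the normalization of section 4 holds at all critical places of $\Sigma$. On cohomology this is the cup product with an invertible class in $H^0$.

Consider the Galois closure over $\Q$ of the field cut out by $\rb$ and $\ov\epsilon$. Call an odd prime \emph{auxiliary} if it is prime to all the data above and its Frobenius in this field is a complex conjugation. Such a prime splits completely in $F$ and is $-1$ modulo $\ell$. Since $\rb$ is totally odd, (\ref{node}) applies at every place above it.

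Let $S$ be a finite set of finite places which contains $\Sigma$, the places above $\ell$, and the places where $\rb$, the algebra or the level ramify. We require that it also contain the following disjoint sets of unramified places:
\begin{itemize}
\item the places above $d+\sharp\Sigma$ auxiliary primes, at which we will change the algebra;
\item two sets $S'$ and $S''$, at which all algebras will be split and all levels maximal. Each consists of the places above one auxiliary prime and, for every quadratic extension from which $\rb$ is induced, one place inert in that extension.
\end{itemize}
For $v\in S'\cup S''$ we replace $R_v$ by its unramified quotient, a power series ring over $O$. For $v|\ell$ let $R_v$ be the reduced $O$-flat ring of \cite{Ki2} for lifts of weight two and determinant $\omega_v\epsilon^{-1}$ which become semistable over a fixed finite extension. We take this extension large enough for the chosen level at $\ell$. We enlarge $O$ so that all components of the $R_v$ are geometrically irreducible.

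We apply the patching construction of \cite{Ki1}, in the functorial form given by an ultrafilter, cf. \cite{Sch} section 9 and \cite{MS}. It is carried out over a finite extension of $\Z_\ell$ and then base changed to $O$. Taylor-Wiles primes exist by (H1), and the required freeness is proposition \ref{known}. We obtain a power series ring $S_\infty$ over $O$, with augmentation ideal $\fa$, and a map to a power series ring $R_\infty$ over $\widehat\bigotimes_{v\in S}R_v$ of the same dimension. For all algebras $D$ and levels $C$ which are unramified outside $S$ and unchanged above $\ell$, we obtain $R_\infty[\Gamma_{\wt E}]$-modules $H_\infty(D,C)$ with the following properties.
\begin{itemize}
\item[(P1)] $H_\infty(D,C)$ is finite free over $S_\infty$, and $H_\infty(D,C)/\fa=H^\omega(D,C)$. The Hecke operators at $S$ act. If $C'\subset C$ is normal and $\omega$ is trivial on $C\cap Z(\A_f)$, then $H_\infty(D,C')$ is projective over $S_\infty[C/C'(C\cap Z(\A_f))]$, with invariants $H_\infty(D,C)$.
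\item[(P2)] $R_\infty$ acts through a quotient $\mathcal R$ which carries a homomorphism $\rho_\infty:\Gamma_F\to GL_2(\mathcal R)$, not necessarily continuous, lifting $\rho^\omega$. At $v\in S$ it is conjugate to the universal lift by a matrix congruent to $1$ modulo $\fa$.
\item[(P3)] A polynomial identity between elements of the $R_v$, matrix entries of the global Galois representation, Galois elements and Hecke operators at $S$ holds on $H_\infty$ if it holds at all Taylor-Wiles levels. There it can be checked on each $\pi$.
\item[(P4)] The factorization of proposition \ref{mono} holds for $H_\infty$, and the cokernel of $\sigma-1$ is free over $S_\infty$.
\end{itemize}
For (P4), note that at each Taylor-Wiles level the two maps split over the group ring of the diamond operators.

For a set $J\subset S$ of places prime to $\ell$, write $R_\infty=R_J\hot R^J$ with $R_J=\widehat\bigotimes_{v\in J}R_v$. Choose a power series ring $A^J\subset R^J$ over $O$, over which $R^J$ is finite. Then $H_\infty(D,C)$ is MCM over $R_J\hot A^J$.

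\begin{lemma}\label{rank}
The rank of $H_\infty(D,C)$ over $R_J\hot A^J$ along the component given by $(\mathcal C_v)_{v\in J}$ is
\[m\prod_{v\in J}\dim\pi_D(y_v)^{C_v},\]
where $y_v$ is a nondegenerate point of $\mathcal C_v$, and $m$ is independent of the $\mathcal C_v$ and the $C_v$ for $v\in J$. The corresponding formula holds for a direct summand cut out by idempotent Hecke operators at $J$.
\end{lemma}
\begin{proof}
Choose a component of $R_v$ for every $v\in S$. The corresponding global deformation ring has dimension at least one (\cite{KW} proposition 4.5) and is finite over $O$ (\cite{Sn} section 6). Under (H1) its points are modular of parallel weight two (\cite{Ki1}, \cite{BD} th\'eor\`eme 3.2.2). Thus every component of $R_\infty$ contains a point $y$ of $R_\infty/\fa$ attached to a cuspidal $\pi$.

The local components of $y$ are nondegenerate, so $R_\infty$ is regular at $y$, cf. \cite{Al} section 1.2. Hence $H_\infty(D,C)$ is free at $y$. By proposition \ref{known} its rank there is $2^d\prod_{v\in S}\dim\pi_D(y_v)^{C_v}$. Each factor depends only on the action of inertia and the monodromy operator. These are constant on the nondegenerate points of a component, cf. \cite{BLGGT} lemma 1.3.4 and \cite{Ki2}. Now sum over the components of $R^J$, weighted by their degrees over $A^J$.
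\end{proof}

We first separate the Galois action. When $r_\mu(\rb)$ is irreducible, the next statement is the familiar argument of \cite{Ca2}.

\begin{proposition}\label{galois}
There is a unique $\mathcal R$-algebra action of $\End_{\mathcal R}(r_\mu(\rho_\infty))$ on $H_\infty(D,C)$ which induces the Galois action. It commutes with Hecke operators and changes of level. Thus
\[H_\infty(D,C)=M_\infty(D,C)\otimes_{\mathcal R}r_\mu(\rho_\infty)\]
for a functorial direct summand $M_\infty(D,C)$.
\end{proposition}
\begin{proof}
Write $\mathbf r=r_\mu(\rho_\infty)$. For elements $\gamma_1,\dots,\gamma_{4^d}$ of $\Gamma_{\wt E}$, let $a\in\mathcal R$ be the determinant of the $\mathbf r(\gamma_i)$ in the standard basis of the matrix algebra. For any $\gamma$, Cramer's rule gives $a\mathbf r(\gamma)=\sum c_i\mathbf r(\gamma_i)$. We claim that $a(a\gamma-\sum c_i\gamma_i)$ kills $H_\infty$. By (P3) it suffices to check this on each $W_\pi$. Either $a$ vanishes there, or $r_\mu(\rho_\pi)$ is irreducible and hence isomorphic to $W_\pi$. So the desired action exists, uniquely, on the open set $U$ where $\mathbf r$ is absolutely irreducible. As $H_\infty$ is MCM, it remains to show that the complement of $U$ has codimension at least two in $\mathrm{Spec}\,R_\infty$.

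Let $r$ be the auxiliary prime in $S'$. Its Frobenius acts on $\mathbf r$ as $\bigotimes_{\tau\in\Zm}g_\tau$, where the $g_\tau$ are the Frobenius elements at distinct places above $r$. Let $h'\in R_{S'}$ be the product of the discriminant of $\bigotimes g_\tau$ and of the traces of Frobenius at all places of $S'$. The eigenvalue ratios of the $g_\tau$ are independent variables, so $h'\not\equiv0\bmod\lambda$. Define $h''$ in the same way. The two elements involve disjoint sets of variables, so their common zero locus has codimension two.

Consider a geometric point of $\mathrm{Spec}\,\mathcal R$ where, say, $h'\neq0$. There $\rho_\infty$ is irreducible. It is not induced, for otherwise $\rb$ would be induced from the same quadratic extension, and one of the traces would vanish. Let $\wt F$ be the Galois closure of $F$. The lines in $V_\tau$ whose $\Gamma_{\wt F}$-orbit has at most two elements are eigenlines of the non scalar element $g_\tau^2$. So there are at most two of them. They are permuted by $\Gamma_{\tau(F)}$, hence there are none. It follows that the $\Gamma_{\wt F}$-conjugates of $g_\tau$ have no common eigenline, and so they generate $\End(V_\tau)$.

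Finally $\bigotimes g_\tau$ has distinct eigenvalues, so each $g_\tau\otimes1$ is a polynomial in it. Therefore the image of $\Gamma_{\wt F}$ spans $\bigotimes\End(V_\tau)$, and the point lies in $U$.
\end{proof}

Now let $(\Lambda,\Pi)$ be one of the following pairs:
\begin{itemize}
\item $(R_v,\Pi_v)$, for a critical place $v\in\Sigma$ at which $D$ splits;
\item $(\Lambda_J,L_J)$, for a set $J\subset\Sigma$ of scalar places of $D$.
\end{itemize}
In the first case we pass to the limit over the levels at $v$. In the second case the patched modules are $\Lambda_J$-modules by (P3), and the levels at $J$ play no role. A \emph{flat multiple} of $\Pi$ is a module $Y\otimes_\Lambda\Pi$, where $Y$ is a finite $R_\infty$-module which is a flat $\Lambda$-module. We then have $Y=\Hom(\Pi,Y\otimes\Pi)$. So this class is stable under finite sums and direct summands.

We record two facts about the first case. Write $K=GL_2(O_{F_v})$, $K_1$ for its first congruence subgroup, and $I_1$ for the pro-unipotent radical of the Iwahori subgroup $I$.

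First, $M_\infty^{SL_2}=0$, so that $\Hom(\Pi,M_\infty)=M_\infty^{(2)}$. Indeed $M_\infty^{SL_2}$ is a sum of eigenspaces for characters of order at most two, and these are unramified because of the action of $\mathfrak Z$. So it lies in $M_\infty^K$ and is killed by $T^2-(q+1)^2$. But $M_\infty^K$ is zero or free over the regular ring $R_v^{ur}\hot A^v$.

Second, let $e$ be the idempotent attached to a nontrivial character $\psi$ of $I_1/K_1=\F_q$. Then $M_\infty^{(2)}\simeq eM_\infty$. To see this, choose a vector of $e\W$ with nonzero image in the generic simple module attached to $\rb_v$. Evaluation at it is a map of exact functors $\Hom(\W,M)\to eM$. Both sides vanish on characters, and the map is an isomorphism of lines on the generic simple module. The claim follows by d\'evissage and completion.

\begin{lemma}\label{lift}
Let $M$ be a direct summand of a patched module.
\begin{enumerate}
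\item Suppose that $M=Y\otimes_\Lambda\Pi$ is a flat multiple. Let $A$ be a power series ring over $O$, acting through the image of $R_\infty$, such that $Y$ is finite over $\Lambda\hot A$ and $\dim\Lambda\hot A=\dim R_\infty$. Then $Y$ is free over $\Lambda\hot A$.
\item Let $x$ be an $M$-regular element of the maximal ideal of $R_\infty$. If $M/x$ is a flat multiple of $\Pi$, so is $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Assume $Y\neq0$. At a finite level, the depth of $Y\otimes\Pi$ is the sum of the depths of $\Pi$ and $Y\otimes_\Lambda k$. So $Y\otimes_\Lambda k$ has depth at least $\dim R_\infty-\dim\Lambda$, and it is free over $A/\lambda$. We conclude by the fiberwise flatness criterion.

(2) Put $Y=\Hom(\Pi,M)$. We claim that $Y/x=\Hom(\Pi,M/x)$. In the first case this is the exactness of Whittaker coinvariants. In the second case $\Ext^1_\Lambda(\Pi,M/x)=0$ by lemma \ref{cone}, so $\Ext^1_\Lambda(\Pi,M)=0$ by Nakayama's lemma, which gives the claim. Now $x$ is $Y$-regular and $Y/x$ is $\Lambda$-flat, hence $Y$ is $\Lambda$-flat. The map $Y\otimes\Pi\to M$ is bijective modulo the $M$-regular element $x$, so it is bijective.
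\end{proof}

\begin{proposition}\label{definite}
Let $D$ be totally definite and split at the critical place $v\in\Sigma$. Then $M=H_\infty(D,C^v)$ is a flat multiple of $\Pi_v$.
\end{proposition}
\begin{proof}
The module $\ov M=M\otimes_{S_\infty}k$ is a space of $k$-valued automorphic forms localized at a non Eisenstein ideal, and so is its smooth dual. By strong approximation, an $SL_2$-invariant form factors through $Nm$. Hence $\ov M$ has no nonzero $SL_2$-invariants or coinvariants.

Put $N=eM$. The group $SL_2$ acts trivially on the kernel and cokernel of $N\otimes_{R_v}\Pi_v\to M$. The cokernel vanishes by Nakayama's lemma. If $N$ is flat over $R_v$, the kernel vanishes too, since $\Pi_v^{SL_2}=0$. By lemma \ref{rank}, $N$ has constant rank over $B=R_v\hot A^v$. So by lemma \ref{free} it suffices to find $j\in R_v$ such that $R_v/\mathrm{Ann}(j)$ is regular and $N/jN$ is free over $S_\infty$.

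Suppose first that $\rb_v$ is unramified. Take
\[j=P_{q-1}(P_{q+1}^2-T^2).\]
It vanishes at all ramified points, and it equals $(q-1)((q+1)^2-T^2)$ in $R_v^{ur}$. So $R_v/\mathrm{Ann}(j)=R_v^{ur}$. For $u\in\F_q$ put $t_u=\left(\begin{smallmatrix}\varpi&[u]\\0&1\end{smallmatrix}\right)$. The group $K'=O_{F_v}^\times t_0^{-1}K_1t_0$ has index $q(q^2-1)$ in $K$. Define $\beta:M^K\to N$ and $\alpha:N\to M^K$ by
\[\beta(m)=\sum_{u\in\F_q}\psi(u)^{-1}t_um,\qquad\alpha(n)=\sum_{g\in K/K'}gt_0^{-1}n .\]
In $\alpha\beta$, the term $u=0$ contributes $q(q^2-1)$. Each other term contributes $\psi(u)^{-1}(q-1)$ times the sum over the vertices at distance two in the tree, and this sum is $T^2-q-1$. Hence
\[\alpha\beta=(q-1)((q+1)^2-T^2).\]
For a nondegenerate point $y$, the space $e\pi_D(y)$ is a line, and $\pi_D(y)^K$ is a line or zero. By (P3) it follows that $\beta\alpha=j$.

Suppose $m\in\ov M^K$ and $\beta(m)=0$. Applying diagonal matrices, we see that all nontrivial Fourier coefficients of $u\mapsto t_um$ vanish. So $t_0m=t_1m$. This vector is fixed by two distinct maximal compact subgroups, hence by $SL_2$, and so $m=0$. Thus $\beta$ is a split injection over $S_\infty$.

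By projectivity, the sum over $K/K'$ identifies $\ov M_K$ with $\ov M^K$. Up to a unit, the transpose of $\alpha\otimes k$ is then the map $\beta$ for $\psi^{-1}$ on the smooth dual of $\ov M$, which is injective by the same argument. So $\alpha$ is surjective. Therefore $N/jN=N/\beta(M^K)$ is free over $S_\infty$.

Suppose now that $\rb_v$ is ramified. Take $j=P_{q^2-1}$. It is nonzero exactly at the Steinberg points, so $R_v/\mathrm{Ann}(j)=R_v^{St}$ is regular. Let $\ov G=PGL_2(\F_q)$, and let $e_{St}$ be the central idempotent of its Steinberg representation. By (P3), $j$ acts on $M^{K_1}$ as $(q^2-1)e_{St}$.

By (P1), $M^{K_1}$ is a sum of modules $P\otimes S_\infty$, with $P$ the projective envelope over $O[\ov G]$ of a simple module. We must show that the cokernel of $j$ on each $eP$ is torsion free. The simple module is not trivial, since $M^K=0$. If it is a nontrivial character, then $e_{St}P=0$. Otherwise it is generic, and $P$ is a direct summand of $O[\ov G]e$. The image of $j$ on $eO[\ov G]e$ has rank one and contains $(q^2-1)e_{St}e$. The coefficient of the identity in this element is $1$, so the image is saturated.
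\end{proof}

\begin{proposition}\label{raise}
Let $w$ lie above an auxiliary prime outside $S'\cup S''$, above which $D$ is split and $C$ is maximal. Assume $d\geq1$, and let $D'$ be as in section 3. If $H_\infty(D',O_{D'_w}^\times C^w)$ is a flat multiple of $\Pi$, so is $H_\infty(D,C)$.
\end{proposition}
\begin{proof}
Let $t=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)\in GL_2(F_w)$. Put $M^0=M_\infty(D,C)$, and let $M^1$ be the summand of $M_\infty(D,IC^w)$ on which $t=-1$. We use the notation of (\ref{node}) at $w$, and argue first at a finite level at $\Sigma$. By lemma \ref{rank}, $M^0$ has some rank $m$ over $R_w^{ur}\hot A^w$. The module $M^1$ has the same rank $m$ on the unramified and Steinberg components, and rank zero on the others.

On these two components, the only nonzero entry of $X_2$ is $b/2$. Inertia at the other places above the auxiliary prime acts trivially. So by proposition \ref{galois}, $bM^1$ is a summand of the image of $\sigma-1$ on $H_\infty(D,IC^w)$, and $M^1/b$ is a summand of its cokernel. By (P4), $bM^1$ is a flat multiple of $\Pi$, and $bM^1$, $M^1/b$ and $M^1[b]$ are MCM. Hence $bM^1$ is free of rank $m$ over $R_w^{St}\hot A^w$, and the four modules
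\[M^0\xrightarrow{\,1-t\,}M^1[b]\lra M^1/b\xrightarrow{\,\mathrm{trace}\,}M^0\]
are free of rank $m$ over $R_w^{ur}\hot A^w$.

The composite is $q+1-T=-x$. The cokernel of the middle map is isomorphic to $bM^1/b^2M^1$, which is free of rank $m$ over $(R_w^{ur}/x)\hot A^w$. So both the composite and the middle map have determinant $x^m$ up to a unit. The outer maps are therefore isomorphisms, and
\[M^0/x\simeq bM^1/b^2M^1,\]
compatibly with the group actions at $\Sigma$.

Apply lemma \ref{lift} (1) to $bM^1$, with a ring $A$ which has $R_w^{St}$ as a tensor factor. Since $b$ is one of its variables, $bM^1/b^2M^1$ is a flat multiple of $\Pi$. By lemma \ref{lift} (2), so is $M^0$.
\end{proof}

\begin{proposition}\label{all}
For the algebra $D$ of the introduction, the patched modules are flat multiples of $\Pi_v$ for every split critical $v\in\Sigma$, and of $L_J$ for every set $J\subset\Sigma$ of scalar places.
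\end{proposition}
\begin{proof}
The first assertion follows from propositions \ref{definite} and \ref{raise}, using one new auxiliary prime for each split real place. The same argument applies to the algebras which occur below.

We prove the second assertion by induction on $\sharp J$, allowing the algebra to vary. It is trivial for $J=\emptyset$. By proposition \ref{raise} we may assume that $D$ is definite and ramified at an auxiliary place. Choose $v\in J$, and put $J'=J-\{v\}$. Let $D''$ be obtained by changing the invariants at $v$ and at one real place. It is a division algebra with $d=1$. Each step of the induction uses one more auxiliary prime, so we have enough of them.

Let $M$ be the module $M_\infty$ for $D''$, with infinite level at $v$. By the first assertion $M=N\otimes_{R_v}\Pi_v$, where $N=eM$ is flat over $R_v$ and $\Pi_v$ is the family for $GL_2(F_v)$. By (P4) and proposition \ref{galois},
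\[H_\infty(D,C)\simeq N\otimes_{R_v}X_2\big((\Pi_v^I)^{\oplus2}\big).\]
We may assume $N\neq0$, so that $N$ is faithfully flat.

We claim that the second factor is $L_v$. The module $\Pi_v^I$ is torsion free and supported on the unramified and Steinberg components, and $X_2$ vanishes on the former. So we may replace $\Pi_v^I$ by its image in the generic fiber of the Steinberg component. There the image of $\Pi_v$ is $St^\circ\otimes_OR_v^{St}$, where $St^\circ$ is the image of $\W$ in the Steinberg representation. The trace $\Pi_v^{I_1}\to\Pi_v^I$ for the group $I/I_1O_{F_v}^\times$ is surjective, because it is so for $M$. Hence the image of $\Pi_v^I$ is $(q-1)(St^\circ)^{I_1}\otimes R_v^{St}$, which is free of rank one. Finally $X_2(X_1|X_2)=0$ over $R_v^{St}$, so $X_2$ induces a surjection from $L_v$ onto its image. This is an isomorphism, since both modules are torsion free of rank one.

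By induction $N=Y\otimes_{\Lambda_{J'}}L_{J'}$ is a flat multiple. Put $B=R_v\hot\Lambda_{J'}\hot A^J$. By lemma \ref{rank}, $Y$ has the same rank $m$ on all components of $B$, and $M^K$ has rank $m$ on the unramified one. The induction hypothesis also applies to $M^K$. Together with lemma \ref{lift} (1), it gives
\[Y\otimes L_{J'}\otimes\Pi_v^K=M^K\simeq(R_v^{ur}\hot L_{J'}\hot A^J)^{\oplus m}.\]
Comparing minimal numbers of generators, we see that $Y$ is generated over $B$ by $m$ elements. Since $B$ is reduced, $Y$ is free. Hence $H_\infty(D,C)\simeq(Y\otimes_{R_v}R_v^{St})\otimes_{\Lambda_J}L_J$ is a flat multiple.
\end{proof}

\section{Cohomology and its reduction modulo $\ell$}
We return to the algebra $D$ of the introduction. For a finite set $\Sigma$ of places prime to $\ell$, a subscript $\Sigma$ denotes the completed tensor product over $v\in\Sigma$. We write $G(\A_f^{\Sigma\ell})$ for the restricted product of the $D_v^\times$ over the finite places outside $\Sigma$ and prime to $\ell$. Theorem \ref{main} is the case $\Sigma=\{v|p\}$ of the following theorem.

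\begin{theorem}\label{global}
For all $\Sigma$ and $\xi$, there are a smooth $\T[G(\A_f^{\Sigma\ell})]$-module $M_\xi^\Sigma$ and an isomorphism
\[H_{\xi,\m}\simeq\big(M_\xi^\Sigma\otimes_{R_\Sigma^\square}\Pi_\Sigma^\square\big)\otimes_\T r_\mu(\rho)\]
of $\T[G(\A_f^\ell)\times\Gamma_{\wt E}]$-modules. If $\xi=O$, then $G(\Q_\ell)$ also acts on $M_\xi^\Sigma$, and the isomorphism is $G(\A_f)$-equivariant.
\end{theorem}
\begin{proof}
We begin with $H^\omega$, at a fixed small level away from $\Sigma$. The bijectivity of an evaluation map can be checked after enlarging $O$. Reducing proposition \ref{all} modulo $\fa$, we see that $H^\omega$ factors at each split critical $v\in\Sigma$, since Whittaker coinvariants commute with this reduction.

Let $J$ be the set of scalar places in $\Sigma$. Put $L=L_J$ and $\Theta_J=\Hom_{\Lambda_J}(L,-)$, and let $\Omega$ be the canonical module of $\Lambda_J$. Write $H_\infty(D,C)=Y\otimes L$ and $Y_0=Y/\fa$, so that $H^\omega(D,C)=Y_0\otimes L$. By lemma \ref{lift} (1), the modules $Y$, $Y\otimes L$ and $Y\otimes\Omega$ are free over $S_\infty$. Since $\Ext^i(\Omega,\Omega)=0$ for $i>0$, it follows that $\Hom(\Omega,Y_0\otimes\Omega)=Y_0$.

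Now $L[1/\ell]$ is invertible, so a map $L\to Y_0\otimes L$ is multiplication by some $z\in Y_0[1/\ell]$. As $\Omega$ is a quotient of $L\otimes L$, the element $z$ also maps $\Omega$ into $Y_0\otimes\Omega$. Thus $z\in Y_0$. This proves that $\Theta_J(H^\omega(D,C))=Y_0$, and that the evaluation map at $J$ is bijective.

Next we apply the functors $\Theta$ one after another. We check at each stage that the evaluation map is bijective. We also check that the result remains projective for the groups $C/C'(C\cap Z(\A_f))$ acting at the places not yet treated, including those outside $\Sigma$.
\begin{itemize}
\item We first take the places covered by proposition \ref{easy} (1). Each $\Theta_v$ is functorially a direct summand, so it preserves projectivity and the factorizations at the other places.
\item We then apply $\Theta_J$ to the resulting module $V$, at a finite level. Let $\Gamma$ be an $\ell$-Sylow subgroup of one of the finite groups above. Both $V$ and $V^\Gamma$ factor at $J$, and the norm $V\to V^\Gamma$ is surjective. By Nakayama's lemma, so is the norm $\Theta_JV\to(\Theta_JV)^\Gamma$. Lifting a basis gives a map $O[\Gamma]^n\to\Theta_JV$. Modulo $\lambda$ it is injective on the socle, hence injective. It is bijective, because $(\Theta_JV)[1/\ell]\simeq V[1/\ell]$ is free over $O[1/\ell][\Gamma]$.
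\item Finally we take the places in case (D). Proposition \ref{easy} (2) gives the factorization, and its exact sequence shows that projectivity is preserved.
\end{itemize}
All these maps are canonical. Passing to the limit over the level, we obtain an equivariant isomorphism $H^\omega=\Theta\otimes_{R_\Sigma}\Pi_\Sigma$, where $\Theta=\Hom(\Pi_\Sigma,H^\omega)$.

We turn to the Galois action, working over $O_0$. For each small $C$, consider the actions of $\End_{\T^\omega}(r_\mu(\rho^\omega))$ on $H^\omega(D,C)$ which induce the Galois action and commute with the full Hecke algebra of level $C$. They form a compact set. It is nonempty by proposition \ref{galois}, whose proof works over $O_0$. These sets form an inverse system, so there is a compatible choice for all $C$. It commutes with $G(\A_f)$, and gives $\Theta=M^\Sigma\otimes_{\T^\omega}r_\mu(\rho^\omega)$ for a direct summand $M^\Sigma$. By lemma \ref{twist}, the theorem holds for $\xi=O$ with the module $M^\Sigma\otimes\mathcal F$.

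For general $\xi$ put $W_n=\mathcal F\otimes\xi/\lambda^n$. Let $C=C_\Sigma C^\Sigma$ be sufficiently small, with $C_\Sigma$ of pro-order prime to $\ell$. Proposition \ref{known} and the Hochschild-Serre spectral sequence give
\[H^d(Sh_{D,C}\times\ov\Q,\mathcal L_\xi)_\m=\varprojlim_n(H^\omega\otimes W_n)^C.\]
The central part of $C^\Sigma$ acts only on $W_n$, and its invariants there have finite length. The remaining invariants are taken under a finite group for which $H^\omega$ and $M^\Sigma$, at a suitable level, are projective. So the norm identifies them with coinvariants, and they commute with $\otimes\,\Pi_\Sigma^{C_\Sigma}$. The inverse limit also commutes with this tensor product, since its terms have finite length and $\Pi_\Sigma^{C_\Sigma}$ is finitely presented. The theorem follows with
\[M_\xi^\Sigma=\varinjlim_{C^\Sigma}\varprojlim_n(M^\Sigma\otimes W_n)^{C^\Sigma}.\qedhere\]
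\end{proof}

Put $\rb^*=\rb^\vee\otimes\ov\epsilon^{-1}$. This is a twist of $\rb$, so it satisfies (H1) and (H2). For $v\nmid\ell$, define $\ov\pi_v$ to be the smooth dual of the fiber at the closed point of the family $\Pi_v$ attached to $\rb_v^*$.

\begin{proof}[Proof of corollary \ref{modl}]
Let $V$ be the left hand side, which we may assume nonzero. Let $\m^*$ be the ideal attached to $\rb^*$. By Poincar\'e duality, $V^C(d)$ is dual to $H^d(Sh_{D,C}\times\ov\Q,O)/\m^*$. Under this duality, the changes of level and the group action away from $\Sigma$ become maps which commute with the actions at $\Sigma$ and with the matrix algebra. So they respect the factorization of theorem \ref{global}. We get
\[V\simeq V^\Sigma\otimes\bigotimes_{v\in\Sigma}\ov\pi_v\otimes r_\mu(\rb)\]
for every $\Sigma$, where $V^\Sigma$ is a smooth representation of the remaining factors of $G(\A_f)$.

Choose $\Sigma$ so large that, at the places outside $\Sigma$ and prime to $\ell$, $D$ is split and $V$ has a nonzero vector fixed by the product $\mathbf K$ of the groups $K_v=GL_2(O_{F_v})$. At such a place $\End(\ov\pi_v)=k$, and $\ov\pi_v$ embeds in the space of Whittaker functions. A spherical Whittaker function with given Hecke eigenvalues is unique up to a scalar, so $\ov\pi_v^{K_v}$ is a line. The choice of a basis vector gives a canonical isomorphism $V\simeq V^{K_v}\otimes\ov\pi_v$. Iterating and passing to the limit, we obtain the corollary with $\ov\pi_\ell=(V^\Sigma)^{\mathbf K}$.
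\end{proof}

The last corollary extends to all dimensions the form of Ihara's lemma proved in \cite{MS}. It also shows that the factor $2^k$ of \cite{Ma} is present at all levels.

\begin{corollary}
If $D$ splits at $v\nmid\ell$, then $\varinjlim_CH^d(Sh_{D,C}\times\ov\Q,k)_\m$ has no nonzero $SL_2(F_v)$-invariant vector. For every small $C$,
\[\dim H^d(Sh_{D,C}\times\ov\Q,k)[\m]=2^d\dim\ov\pi_\ell^{C_\ell}\prod_{v\nmid\ell}\dim\ov\pi_v^{C_v},\]
and each scalar place of $D$ contributes a factor $2$.
\end{corollary}
\begin{proof}
If there were a nonzero invariant vector, there would be one killed by $\m$. This is impossible by corollary \ref{modl}, since $\ov\pi_v$ embeds in the space of Whittaker functions. The formula follows by taking $C$-invariants in corollary \ref{modl}. At a scalar place the matrix $(X_1|X_2)$ vanishes at the closed point, so $L_v\otimes k$ is the trivial representation of dimension two.
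\end{proof}

\begin{thebibliography}{BLGGT}
\bibitem[Al]{Al} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[Bl]{Bl} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, arXiv:math/0511007.
\bibitem[BD]{BD} C. Breuil, F. Diamond, \emph{Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'ENS 47 (2014).
\bibitem[BDJ]{BDJ} K. Buzzard, F. Diamond, F. Jarvis, \emph{On Serre's conjecture for mod $\ell$ Galois representations over totally real fields}, Duke Math. J. 155 (2010).
\bibitem[CT]{CT} A. Caraiani, M. Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, Compos. Math. 159 (2023).
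\bibitem[Ca1]{Ca1} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compos. Math. 59 (1986).
\bibitem[Ca2]{Ca2} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[CH]{CH} J. Chi, T. Haines, \emph{On the cohomology of simple Shimura varieties with non quasi-split local groups}, arXiv:2501.12127.
\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[Da]{Da} J.-F. Dat, \emph{Th\'eorie de Lubin-Tate non ab\'elienne $\ell$-enti\`ere}, Duke Math. J. 161 (2012).
\bibitem[Di]{Di} F. Diamond, \emph{The Taylor-Wiles construction and multiplicity one}, Invent. Math. 128 (1997).
\bibitem[Dim]{Dim} M. Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'ENS 38 (2005).
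\bibitem[Ei]{Ei} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Grad. Texts in Math. 150.
\bibitem[Em]{Em} M. Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $GL_{2/\Q}$}, preprint (2011).
\bibitem[EH]{EH} M. Emerton, D. Helm, \emph{The local Langlands correspondence for $GL_n$ in families}, Ann. Sci. \'ENS 47 (2014).
\bibitem[HL]{HL} L. Hamann, S. Y. Lee, \emph{Torsion vanishing for some Shimura varieties}, preprint (2023).
\bibitem[He]{He} D. Helm, \emph{Whittaker models and the integral Bernstein center for $GL_n$}, Duke Math. J. 165 (2016).
\bibitem[HM]{HM} D. Helm, G. Moss, \emph{Converse theorems and the local Langlands correspondence in families}, Invent. Math. 214 (2018).
\bibitem[IKM]{IKM} S. Iyengar, C. Khare, J. Manning, \emph{Freeness of Hecke modules at non-minimal levels}, preprint (2022).
\bibitem[Ja]{Ja} F. Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compos. Math. 116 (1999).
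\bibitem[KW]{KW} C. Khare, J.-P. Wintenberger, \emph{Serre's modularity conjecture (II)}, Invent. Math. 178 (2009).
\bibitem[Ki1]{Ki1} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).
\bibitem[Ki2]{Ki2} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Ma]{Ma} J. Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).
\bibitem[MS]{MS} J. Manning, J. Shotton, \emph{Ihara's lemma for Shimura curves over totally real fields via patching}, Math. Ann. 379 (2021).
\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Eichler-Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'ENS 51 (2018).
\bibitem[Re1]{Re1} H. Reimann, \emph{The semi-simple zeta function of quaternionic Shimura varieties}, Lecture Notes in Math. 1657.
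\bibitem[Re2]{Re2} H. Reimann, \emph{On the zeta function of quaternionic Shimura varieties}, Math. Ann. 317 (2000).
\bibitem[Ri]{Ri} K. Ribet, \emph{Multiplicities of Galois representations in Jacobians of Shimura curves}, Israel Math. Conf. Proc. 3 (1990).
\bibitem[Sa]{Sa} T. Saito, \emph{Weight spectral sequences and independence of $\ell$}, J. Inst. Math. Jussieu 2 (2003).
\bibitem[Sch]{Sch} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin-Tate tower}, Ann. Sci. \'ENS 51 (2018).
\bibitem[Sh]{Sh} X. Shen, \emph{On the cohomology of some simple Shimura varieties with bad reduction}, arXiv:1411.0245.
\bibitem[Sho]{Sho} J. Shotton, \emph{The Breuil-M\'ezard conjecture when $l\neq p$}, Duke Math. J. 167 (2018).
\bibitem[Sn]{Sn} A. Snowden, \emph{On two dimensional weight two odd representations of totally real fields}, arXiv:0905.4266.
\bibitem[TX]{TX} Y. Tian, L. Xiao, \emph{On Goren-Oort stratification for quaternionic Shimura varieties}, Compos. Math. 152 (2016).
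\bibitem[Wi]{Wi} A. Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995).
\bibitem[YZ]{YZ} X. Yang, X. Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, preprint (2025).
\end{thebibliography}

\end{document}
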